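# Convexity of Teichmüller classes and the holomorphic couch theorem for all Riemann surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two quasiconformal maps in the same Teichmüller class are joined by an isotopy whose distortion tensor lies, almost everywhere, below the linear interpolation of the two given distortion tensors. It follows that on every hyperbolic Riemann surface, and for every $K$, the $K$-quasiconformal maps in a class form an empty or contractible space. In particular, the extremal maps with given boundary values form a contractible space. We then extend Fortier Bourque's holomorphic couch theorem to arbitrary Riemann surfaces, and show that the conformal embeddings in a non-abelian homotopy class form a compact absolute retract.

## 1. Introduction

Riemann surfaces are connected, and no finiteness is assumed. Let $S$ and $Y$ be hyperbolic Riemann surfaces. A *Teichmüller class* $\tau$ is the set of quasiconformal homeomorphisms $S\to Y$ homotopic to a given one relative to the ideal boundary. For closed surfaces this is a homotopy class. For the disc it is the set of maps with given boundary values. Maps in the class of the identity are called *trivial*.

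The *distortion tensor* of a quasiconformal map is
$$G_f=\frac{Df^{T}Df}{\det Df}.$$
It is positive and symmetric, has determinant $1$, and its larger eigenvalue is the pointwise dilatation. Thus $f$ is $K$-quasiconformal exactly when $G_f\le KI$. Here and below, inequalities between tensors are inequalities of quadratic forms, almost everywhere. We write $K(f)$ for the maximal dilatation.

Belonging to a Teichmüller class is a nonlinear condition on $G_f$. Our main result says that the set of tensors lying *above* some $G_f$, $f\in\tau$, is nevertheless convex.

**Theorem A (convexity).** *Any $f_0,f_1\in\tau$ are joined by an isotopy $(f_t)_{0\le t\le1}$ in $\tau$ such that*
$$G_{f_t}\le(1-t)\,G_{f_0}+t\,G_{f_1}$$
*and $\log K(f_t\circ f_s^{-1})\le|t-s|\,\big(K(f_1\circ f_0^{-1})-1\big)$.*

The dilatation of $f_t$ at a point therefore never exceeds the larger of the two given dilatations there. In particular, $f_t$ is conformal wherever both $f_0$ and $f_1$ are.

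Call a set $\mathcal K$ of tensors on $S$ *solid* if it is convex, uniformly bounded and closed under almost everywhere convergence, and if $0\le A'\le A\in\mathcal K$ implies $A'\in\mathcal K$. The *strong topology* on a uniformly quasiconformal subset of $\tau$ is that of local convergence in measure of Beltrami coefficients. It is the same as locally uniform convergence together with convergence in $W^{1,2}_{\rm loc}$.

**Theorem B.** *If $\mathcal K$ is solid, then $\{f\in\tau:G_f\in\mathcal K\}$, with the strong topology, is either empty or homeomorphic to a retract of a convex subset of a Hilbert space. In the latter case it is contractible and locally contractible.*

**Corollary C.**

1. *For every $K$, the $K$-quasiconformal maps in $\tau$ form an empty or contractible space in the strong topology. Any two are isotopic through $K$-quasiconformal maps in $\tau$. The same holds when $K$ is a bounded measurable function on $S$.*
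2. *The extremal maps in any Teichmüller class form a contractible space in the strong topology.*
3. *For every $n$, each trivial $K$-quasiconformal map is a composition of $n$ trivial maps of dilatation at most $1+(K-1)/n$.*

For a conformal embedding $h:X\to Y$, let $\mathcal E(X,Y,h)$ be the space of conformal embeddings homotopic to $h$, with the compact-open topology.

**Theorem D (the couch theorem for all Riemann surfaces).** *Let $h:X\to Y$ be a conformal embedding between arbitrary Riemann surfaces.*

1. *If $h_*\pi_1(X)$ is non-abelian, then $\mathcal E(X,Y,h)$ is a compact absolute retract. In particular, it is contractible and locally contractible.*
2. *If $h$ is not null-homotopic, then every conformal embedding homotopic to $h$ is isotopic to $h$ through conformal embeddings.*

For example, on any domain in the sphere, the univalent meromorphic functions fixing three given points of the domain form a compact absolute retract. The hypothesis in (2) is needed for a topological reason: the embeddings $z$ and $r/z$ of $\{r<|z|<1\}$ in the disc are homotopic but not isotopic.

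### Previous results

Earle and Eells [EE] proved that the identity component of the diffeomorphism group of a closed hyperbolic surface is contractible. Using the barycentric extension of Douady and Earle [DE], Earle and McMullen [EM] proved that a trivial map of any hyperbolic surface is isotopic to the identity through uniformly quasiconformal trivial maps. These constructions allow the dilatation to grow. Corollary C(1) removes this loss, pointwise and for families. The factorization problem in Corollary C(3) was studied for the disc by Reich [Re].

Extremal maps with given boundary values need not be unique. Strebel [St2] showed that the set of their values at one point is compact, connected and without holes, and Earle and Lakic [EL] extended the study of this variability set to general surfaces. Corollary C(2) determines the homotopy type of the whole space of extremal maps.

Fortier Bourque [FB] proved the contractibility and isotopy statements of Theorem D when both $\pi_1(X)$ and $\pi_1(Y)$ are finitely generated. In the same setting, Kahn, Pilgrim and Thurston [KPT] characterized the classes that contain a conformal embedding. Both papers rest on Ioffe's description of extremal embeddings of finite surfaces. To my knowledge Theorems A and B are new even for closed surfaces and for the disc, and the absolute retract property in Theorem D is new even for finite surfaces.

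### Method

Theorem A comes from a pointwise dual form of the Reich–Strebel inequality. The use of that inequality together with the Hahn–Banach theorem goes back to Reich, and is central in [BLMM]. Theorem B follows because the determinant makes the convexity uniform.

Theorem D takes more work, since a conformal embedding need not extend to a homeomorphism of $Y$. We use several-point versions of the "blob" of [FB] and show that they are locally paraconvex in the sense of Michael [Mi]. The results of [FB] are not used.

## 2. Preliminaries

### Tensors and quadratic differentials

A *tensor* is a bounded measurable field of symmetric endomorphisms of the tangent planes. It can be written $bI+[a]$, where $b$ is a real function, $a$ is a Beltrami differential, and $[a]$ is the trace-free tensor with $\langle[a]v,v\rangle=\operatorname{Re}(a\bar v^2)$. The eigenvalues of $[a]$ are $\pm|a|$. If $f$ has Beltrami coefficient $\mu$, then
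$$G_f-I=\frac{2}{1-|\mu|^2}\big(|\mu|^2I+[\mu]\big).\tag{1}$$
Put $f^*A=Df^T(A\circ f)Df/\det Df$ and $f_*=(f^{-1})^*$. These operations are linear and preserve order. We have $G_{g\circ f}=f^*G_g$ and $G_{g\circ f^{-1}}=f_*G_g$. Hence
$$K(g\circ f^{-1})\le\kappa\iff G_g\le\kappa G_f\iff G_f\le\kappa G_g.\tag{2}$$

Let $\mathcal Q(Y)$ be the space of integrable holomorphic quadratic differentials, with norm $\|q\|=\int|q|$. Let $\mathcal Q(Y)^\perp$ be its annihilator among bounded Beltrami differentials. For any integrable quadratic differential $q$ put
$$\ell_q(bI+[a])=\int\big(b|q|+\operatorname{Re}(aq)\big),\qquad E(q,f)=\ell_q(G_f-I).$$
The functional $\ell_q$ is linear and preserves order.

### Standard facts

We use the following; see [AIM], [GL].

**(F1)** A trivial map of $Y=\mathbb D/\Gamma$ has a lift $\tilde f$ equal to the identity on $\partial\mathbb D$. This lift commutes with $\Gamma$ and moves points a bounded hyperbolic distance. The $K$-quasiconformal maps in a class $\tau$ are compact for locally uniform convergence. If their Beltrami coefficients converge almost everywhere, then the maps converge strongly to a map in $\tau$ with the limiting coefficient.

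**(F2)** For a fixed tensor $A$, the condition $G_f\le A$ is closed under locally uniform convergence in $\tau$. Indeed, in a chart it reads $|Df\,v|^2\le\langle Av,v\rangle\det Df$ for all constant vectors $v$. The left side is weakly lower semicontinuous, and the Jacobians converge weakly in $L^1_{\rm loc}$.

**(F3) The main inequality** (Reich–Strebel [RS]; Strebel [St1] and Bers [Be2] for arbitrary surfaces). If $f$ is trivial and $q\in\mathcal Q(Y)$, then $E(q,f)\ge0$.

**(F4) The Bers projection.** There is a holomorphic map $\Phi$ from the unit ball of Beltrami differentials on $Y$ to a Banach space, whose zeros are exactly the coefficients of trivial maps. Its derivative at $0$ is onto and has kernel $\mathcal Q(Y)^\perp$.

**Lemma 2.1.** *Let $Z\subsetneq Y$ be compact, possibly empty, and let $\lambda\in\mathcal Q(Y)^\perp$ vanish on $Z$. For small $s>0$ there are trivial maps $w_s$ whose coefficients vanish on $Z$ and equal $s\lambda+o(s)$ in $L^\infty$. Consequently*
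$$G_{w_s}=(1-s)I+s\,(I+2[\lambda])+o(s).$$

*Proof.* By normal families and the identity theorem, $\|q\|\le C\int_{Y\setminus Z}|q|$ on $\mathcal Q(Y)$. By Hahn–Banach, every Beltrami differential is then congruent modulo $\mathcal Q(Y)^\perp$ to one vanishing on $Z$. So the restriction of $\Phi$ to differentials vanishing on $Z$ still has surjective derivative at $0$. By Lyusternik's form of the implicit function theorem, each vector in the kernel of this derivative is tangent to the zero set. The last formula follows from (1). ∎

**Lemma 2.2.** *Let $A$ be a tensor with $\operatorname{tr}A\ge0$. Let $L$ be a real-linear functional on a real space of integrable quadratic differentials, with $L(q)\le\ell_q(A)$. Then there is a trace-free tensor $H\le A$ with $\ell_q(H)=L(q)$ on that space.*

*Proof.* Write $A=bI+[a]$, so that $b\ge0$. The functional $L(q)-\operatorname{Re}\int aq$ is dominated by the seminorm $\int b|q|$. Extend it to all integrable differentials with the same bound. The extension is $\operatorname{Re}\int eq$ for some $e$ with $|e|\le b$. Take $H=[a+e]$. ∎

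## 3. Convexity

The key point is that from any map in $\tau$ there is a direction, tangent to $\tau$, that points at or below any other map in $\tau$.

**Lemma 3.1.** *For $f,g\in\tau$ there is $\lambda\in\mathcal Q(Y)^\perp$ with $I+2[\lambda]\le f_*G_g$.*

*Proof.* The map $g\circ f^{-1}$ is trivial and has distortion tensor $f_*G_g$. The tensor $A=f_*G_g-I$ has non-negative trace by (1), and $\ell_q(A)\ge0$ on $\mathcal Q(Y)$ by (F3). Apply Lemma 2.2 with $L=0$. ∎

**Proof of Theorem A.** Fix $t$ and put $A=(1-t)G_{f_0}+tG_{f_1}$. By (F1) and (F2) there is a least $m$ for which some $f\in\tau$ satisfies $G_f\le mA$. We show that $m\le1$.

Apply Lemma 3.1 to the pairs $(f,f_0)$ and $(f,f_1)$, and take the convex combination of the results. This gives $\lambda\in\mathcal Q(Y)^\perp$ with $I+2[\lambda]\le f_*A$. Let $w_s$ be given by Lemma 2.1. Then $w_s\circ f\in\tau$, and
$$G_{w_s\circ f}=f^*G_{w_s}\le(1-s+o(s))\,G_f+sA\le\big(m-s(m-1)+o(s)\big)A.$$
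If $m>1$, this contradicts minimality. We have proved:
$$\text{for each } t\in[0,1] \text{ there is } f\in\tau \text{ with } G_f\le(1-t)G_{f_0}+tG_{f_1}.\tag{3}$$
Put $\kappa=K(f_1\circ f_0^{-1})$. By (2), any such $f$ satisfies
$$K(f\circ f_0^{-1})\le1+t(\kappa-1),\qquad K(f_1\circ f^{-1})\le1+(1-t)(\kappa-1).\tag{4}$$

Define $f_t$ for dyadic $t$ by repeatedly applying (3) with parameter $1/2$ to neighbouring maps. The tensor inequality of the theorem holds by induction. By (4), neighbours at level $n$ differ by a map of dilatation at most $1+2^{-n}(\kappa-1)$. This gives the second inequality for dyadic $s,t$. The Beltrami coefficients therefore extend to a continuous path in $L^\infty$, which defines the required isotopy by (F1). ∎

**Proof of Theorem B.** Suppose $\mathcal F=\{f\in\tau:G_f\in\mathcal K\}$ is non-empty, and choose $K$ with $G_f\le KI$ on $\mathcal F$. Fix a probability measure $\rho$ on $S$ with smooth positive density, and let $\|\cdot\|_\rho$ be the $L^2(\rho)$ norm on tensors. By (F1), the map $f\mapsto G_f$ identifies $\mathcal F$, with its strong topology, with a closed subset of this Hilbert space.

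Let $\mathcal W$ be the convex set of tensors $W$ with $K^{-1}I\le W\le KI$. Put
$$J_W(f)=\int_S\operatorname{tr}(WG_f)\,d\rho .$$
Given $f,g\in\mathcal F$, let $A=\frac12(G_f+G_g)$, and use (3) to choose $h\in\tau$ with $G_h\le A$. Then $h\in\mathcal F$, because $\mathcal K$ is solid. Since $0\le G_h\le A\le KI$, we have pointwise
$$K^2\operatorname{tr}\big(W(A-G_h)\big)\ \ge\ K\operatorname{tr}(A-G_h)\ \ge\ \det A-\det G_h\ =\ \tfrac14\big(\operatorname{tr}(G_f^{-1}G_g)-2\big).$$
If $k^{\pm1}$ are the eigenvalues of $G_f^{-1}G_g$, the last expression is $(k-1)^2/4k$. This is at least a positive constant, depending on $K$, times $|G_f-G_g|^2$. Hence, for some $c=c(K)>0$,
$$J_W(h)\le\tfrac12\big(J_W(f)+J_W(g)\big)-c\,\|G_f-G_g\|_\rho^2.\tag{5}$$

By (5), every minimizing sequence for $J_W$ in $\mathcal F$ is Cauchy. So there is a unique minimizer $R(W)\in\mathcal F$. For $f=R(W)$ and $g=R(W')$, inequality (5) gives $J_W(g)-J_W(f)\ge2c\|G_f-G_g\|_\rho^2$, and likewise with the roles exchanged. Adding,
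$$4c\,\|G_f-G_g\|_\rho^2\le\int\operatorname{tr}\big((W-W')(G_g-G_f)\big)\,d\rho\le\|W-W'\|_\rho\,\|G_f-G_g\|_\rho .$$
Thus $R:\mathcal W\to\mathcal F$ is Lipschitz.

Finally, $\operatorname{tr}(G_f^{-1}G_g)\ge2$, with equality when $g=f$. So $R(G_f^{-1})=f$, and $R$ is a continuous left inverse of the continuous map $f\mapsto G_f^{-1}\in\mathcal W$. ∎

**Proof of Corollary C.** For (1) take $\mathcal K=\{A:0\le A\le KI\}$. Part (2) is the case where $K$ is the least dilatation in $\tau$. For (3), apply (3) and (4) to the identity and the given map with $t=1/n$, and use induction on $n$. ∎

## 4. Finite-dimensional approximations to a space of embeddings

In Sections 4 and 5 we assume that $h_*\pi_1(X)$ is non-abelian. Identify $X$ with $h(X)\subset Y=\mathbb D/\Gamma$ and write $\mathcal E=\mathcal E(X,Y,h)$. If $X$ is compact then $\mathcal E$ is a point, so assume that it is not. A map $g:X\to Y$ is homotopic to the inclusion exactly when it has a lift $\tilde g$, defined on the preimage of $X$ in $\mathbb D$, that commutes with $\Gamma$. This lift is unique.

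Exhaust $X$ by compact connected smooth subsurfaces $X_n\subset\operatorname{int}X_{n+1}$, such that $\pi_1(X_1)$ has non-abelian image in $\Gamma$. Choose a conformal coordinate $z$ on a neighbourhood of a closed disc $\overline{D_4}\subset\operatorname{int}X_1$, where $D_R=\{|z|<R\}$, and fix a lift of this disc to $\mathbb D$. Choose distinct points $x_1,x_2,\ldots\in D_1$, with lifts $\tilde x_i$, and put $P_N=\{x_1,\dots,x_N\}$.

**Lemma 4.1.** *Let $f_j:X_{n_j}\to Y$ be embeddings homotopic to the inclusion, with $n_j\to\infty$ and dilatations tending to $1$. Then a subsequence converges locally uniformly, together with its lifts, to an element of $\mathcal E$. In particular $\mathcal E$ is compact.*

*Proof.* The lifts form a normal family. A limit is holomorphic, takes values in $\overline{\mathbb D}$, and commutes with $\Gamma$. It is not constant on any component of the preimage of $X$, because a non-abelian subgroup of $\Gamma$ fixes no point of $\overline{\mathbb D}$. So it descends to a non-constant holomorphic map $X\to Y$, which is injective by Hurwitz's argument. ∎

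**Lemma 4.2.** *There are constants $K_n>1$ such that, for every $g\in\mathcal E$, the restriction $g|X_n$ extends to a trivial $K_n$-quasiconformal map of $Y$.*

*Proof.* A boundary curve of $X_n$ bounds a disc in $Y$ exactly when its image under $g$ does. These discs are complementary components of $X_n$ and $g(X_n)$, since neither subsurface lies in a disc. Adding them extends $g|X_n$ to a smooth embedding of an incompressible subsurface. The extension is homotopic to the inclusion because $\pi_2(Y)=0$. By the theorems of Baer and Epstein [Ep], it is the restriction of a diffeomorphism isotopic to the identity with compact support.

If $g'$ is near $g$ in $\mathcal E$, it is $C^1$-close to $g$ on $X_{n+1}$. A cutoff then turns an extension of $g|X_{n+1}$ into an extension of $g'|X_n$ with nearly the same dilatation. Compactness of $\mathcal E$ gives a uniform bound. ∎

Let $A_n$ equal $I$ on $X_n$ and $K_nI$ elsewhere, and put
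$$\mathcal F_n=\{f:Y\to Y\text{ trivial}:\ G_f\le A_n\}.$$

Call two trivial maps *$N$-equivalent* if they agree on $P_N$ and their restrictions to $Y\setminus P_N$ lie in the same Teichmüller class. Let $M_N$ be the set of equivalence classes $[f]_N$; thus $M_0$ is a point. This is the fibre of the forgetful map between the Teichmüller spaces of $Y\setminus P_N$ and $Y$. It is a manifold with local coordinates
$$\zeta([f]_N)=\big(\tilde f(\tilde x_1),\dots,\tilde f(\tilde x_N)\big)\in\mathbb C^N$$
(see [Be1]). Nearby classes are obtained by postcomposing with diffeomorphisms close to the identity and supported near $f(P_N)$. We give $M_N$ the flat metric pulled back by $\zeta$. Each point of $M_N$ is itself a Teichmüller class, so Theorem B applies to it.

**Lemma 4.3.** *Let $f_j,f$ be trivial maps whose lifts satisfy $\tilde f_j\to\tilde f$ uniformly over $X_2$ in the hyperbolic metric. Then $[f_j]_N\to[f]_N$. No bound on the dilatations is needed.*

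*Proof.* After correcting $f_j$ by small diffeomorphisms, we must prove the following: a trivial map $\psi$ that fixes $P_N$, and whose lift is close enough to the identity over $X_2$, is trivial on $Y\setminus P_N$.

Consider the geodesic homotopy from the identity to $\psi$. Its tracks have bounded length and are short on $X_2$. Let $Z$ be a component of $Y\setminus\operatorname{int}X_1$. It is $\pi_1$-injective, since $X_1$ is connected and does not lie in a disc. So the cover of $Y$ corresponding to $\pi_1(Z)$ contains a copy of $Z$ and retracts onto it.

Over $Z\setminus\operatorname{int}X_2$, lift the homotopy to this cover and compose with the retraction. This changes nothing near $\partial X_2$ or outside a compact set. It changes nothing at times $0$ and $1$ either, because $\psi(\operatorname{int}X_2)\supset X_1$ and hence $\psi(Z\setminus\operatorname{int}X_2)\subset Z$.

In the new homotopy, only points very near $P_N$ have tracks meeting $P_N$. Since $Y\setminus P_N$ deformation retracts onto the complement of small discs about $P_N$, the claim follows. ∎

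For $g\in\mathcal E$, define $[g]_N$ using any trivial extension of $g|X_2$. By Lemma 4.3 this is well defined and continuous. Let $B_N\subset M_N$ be the image of $\mathcal E$. Compactness and the identity theorem give
$$\mathcal E=\varprojlim B_N.\tag{6}$$
Lemmas 4.1 and 4.3 also give the following statement.

**(Lim)** *If $f_j$ are trivial maps with $G_{f_j}\le m_jA_{n_j}$, where $n_j\to\infty$ and $m_j\to1$, then along a subsequence $f_j|X\to g\in\mathcal E$ and $[f_j]_N\to[g]_N$ for every $N$.*

A non-empty compact subset of a manifold is *cell-like* if it is null-homotopic in each of its neighbourhoods. Cell-like sets are connected.

**Proposition 4.4.** *For $0\le N<N'$, every fibre of $B_{N'}\to B_N$ is cell-like. In particular each $B_N$ is cell-like, and $\mathcal E$ is connected.*

*Proof.* Let $F$ be the fibre over $b$. It lies in the fibre $M_b$ of $M_{N'}\to M_N$, which is a manifold. Let $O$ be a neighbourhood of $F$ in $M_b$. By Theorem B the space
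$$\mathcal G=\{f\in b:\ G_f\le(1+1/n)A_n\}$$
is contractible. By (Lim), its image in $M_b$ lies in $O$ if $n$ is large. Fix such an $n$. It suffices to find a continuous section $F\to\mathcal G$.

Given $\eta>0$, triangulate $M_b$ finely, and consider the finite complex formed by the simplices meeting $F$ and their faces. For each simplex $\sigma$ of this complex choose a nearby point $b_\sigma\in F$. Choose also a $C^1$-continuous family of $(1+\eta)$-quasiconformal diffeomorphisms $\phi_y$, $y\in\sigma$, that carry the class $b_\sigma$ to the class $y$ by postcomposition.

We construct a section over the $k$-skeleton satisfying $G\le(1+\eta)^{2k+1}A_n$. At a vertex $y$, take $\phi_y\circ f$ with $f\in b_y\cap\mathcal F_n$, using Lemma 4.2. For a $(k+1)$-simplex $\sigma$, compose the section on $\partial\sigma$ with $\phi_y^{-1}$. This gives a map from $\partial\sigma$ to
$$\{f\in b_\sigma:\ G_f\le(1+\eta)^{2k+2}A_n\},$$
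which is contractible by Theorem B. Extend the map over $\sigma$ and compose with $\phi_y$.

Since $k\le\dim M_b$, the section takes values in $\mathcal G$ when $\eta$ is small. The last assertions follow from the case $N=0$ and from (6). ∎

## 5. The sets $B_N$ are neighbourhood retracts

Assume that $\mathcal E$ has more than one point. We will show that, for large $N$, the set $B_N$ is nearly convex at small scales. Its normal vectors come from residues of quadratic differentials. The difficulty is that these residues may be very small compared with the differentials themselves.

### 5.1. An inequality for two maps

For a quadratic differential $q$, put $\alpha=\operatorname{Re}\sqrt q$ and $\beta=\operatorname{Im}\sqrt q$. These are $1$-forms defined up to sign. We write $|\omega\pm\omega'|$ for the smaller of the two values at each point. This distance satisfies the triangle inequality, and
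$$|q-q'|\le|\beta\pm\beta'|\,(|\beta|+|\beta'|).\tag{7}$$
A change of variables gives $\int|f_*\beta|^2=\ell_q(G_f)$ and $\int|f_*\alpha|^2=\ell_{-q}(G_f)$.

Let $f_1,f_2$ lie in one Teichmüller class of maps defined on $S$, and let $q\in\mathcal Q(S)$. The *new main inequality* states that $E(-q,f_1)+E(q,f_2)\ge0$, that is,
$$\int|f_{1*}\alpha|^2+\int|f_{2*}\beta|^2\ge2\|q\|.$$
It was introduced by Marković [Ma] and is proved for arbitrary hyperbolic surfaces by Sagman and Šarić [SS].

We may apply it after any quasiconformal change of the conformal structure of the target. The pointwise infimum of $|\omega|^2+|\omega'|^2$ over conformal structures is $2|\omega\wedge\omega'|$. Minimizing pointwise among structures of dilatation at most $k$, and letting $k\to\infty$, we obtain
$$\int|f_{1*}\alpha\wedge f_{2*}\beta|\ge\|q\|.$$
Since $|\omega|^2+|\omega'|^2-2|\omega\wedge\omega'|=|{*\omega}\pm\omega'|^2$, it follows that
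$$\int|{*f_{1*}\alpha}\pm f_{2*}\beta|^2\le E(-q,f_1)+E(q,f_2).\tag{8}$$

### 5.2. Setting

Put $\theta=1/100$. By compactness and the identity theorem, elements of $\mathcal E$ with the same image in $M_N$ are arbitrarily close to each other when $N$ is large. By (Lim), for each large $N$ there is therefore $r>0$ with the following property. If $n$ is large, $f\in\mathcal F_n$, $g\in\mathcal E$ and $d([f]_N,[g]_N)<r$, then
$$|f^{-1}g(z)-z|<\theta\quad\text{and}\quad|(f^{-1}g)'(z)-1|<\theta\qquad(z\in D_3).\tag{9}$$
Fix such an $N$ and drop it from the notation. We will decrease $r$ finitely many times. Constants $C$ are independent of $n$, $f$, $g$ and $q$.

For such $f$ and $g$, extend $g|X_n$ to $\hat g\in\mathcal F_n$ and put $\psi=\hat g\circ f^{-1}$. Use $f$ to regard $z$ as a coordinate on $f(D_4)\subset Y$. In this coordinate $\psi$ is the map in (9). Put
$$t_i=\psi(x_i)-x_i,\qquad t=(t_1,\dots,t_N).$$
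For $q\in\mathcal Q(Y\setminus f(P))$, write on $D_4$
$$q=\Big(q^0(z)+\sum_i\frac{\nu_i}{z-x_i}\Big)dz^2,$$
with $q^0$ holomorphic and $\nu=(\nu_1,\dots,\nu_N)$. Define
$$\Lambda(q)=\ell_q(f_*A_n-I).$$
Since $G_f\le A_n$, we have $f_*A_n\ge I$, and so $\Lambda\ge0$.

Fix discs $U_i$ centred at $x_i$ whose doubles $2U_i$ have disjoint closures in $D_1$. Put $U=\bigcup U_i$ and $V=D_3\setminus\overline{D_1}$. For small $r$ we have $\psi(U_i)\subset2U_i$ and $U_i\subset\psi(2U_i)$.

**Lemma 5.1.** *Let $\phi_1,\phi_2$ be diffeomorphisms supported in $U$ with $\phi_1(x_i)=\psi(\phi_2(x_i))$ for all $i$. Then*
$$\int_V|\psi^*\beta\pm\beta|^2\le\Lambda(q)+E(-q,\phi_1)+E(q,\phi_2).$$

*Proof.* Since $[g]$ is near $[f]$, the map $\psi$ is Teichmüller equivalent on $Y\setminus f(P)$ to a diffeomorphism $\phi_0$ supported in $U$. So $\psi\phi_2$ is equivalent to $(\psi\phi_2\psi^{-1})\phi_0$. This map is supported in the discs $2U_i$ and agrees with $\phi_1$ at their centres. By Alexander's trick it is equivalent to $\phi_1$.

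Apply (8) to $\phi_1$ and $\psi\phi_2$. Since $\psi$ is conformal on $U$,
$$E(q,\psi\phi_2)=E(q,\psi)+E(q,\phi_2).$$
Also $E(q,\psi)\le\Lambda(q)$, because $G_\psi=f_*G_{\hat g}\le f_*A_n$. On $\psi(V)$ the integrand in (8) is $|\beta\pm\psi_*\beta|^2$. Pulling back by the conformal map $\psi|V$ proves the lemma. ∎

Suppose $\phi=\mathrm{id}+u$ is supported in $U$ and $|Du|\le1/2$. By (1), $G_\phi-I=2[u_{\bar z}]+O(|Du|^2)$. The Cauchy–Green formula therefore gives
$$|E(q^0,\phi)|\le C\int|Du|^2|q^0|,\tag{10}$$
$$E(q,\phi)=E(q^0,\phi)-2\pi\operatorname{Re}\sum_i\nu_iu(x_i)+O\big(\|Du\|_\infty^2|\nu|\big).\tag{11}$$

### 5.3. A Harnack inequality

**Lemma 5.2.** *For all large $n$, all $f\in\mathcal F_n$, all $q\in\mathcal Q(Y\setminus f(P))$ and each $i$,*
$$\int_{D_2}|q^0|\le C\big(\Lambda(q)+|\nu|+|q^0(x_i)|\big).$$

*Proof.* Otherwise there are $n_j\to\infty$, $f_j\in\mathcal F_{n_j}$, differentials $q_j$ and an index $i$, such that $\int_{D_2}|q_j^0|=1$ while all three terms on the right tend to $0$. Passing to a subsequence, $f_j\to f\in\mathcal E$, and $q_j^0\to Q$ locally uniformly on $D_2$, with $Q(x_i)=0$.

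Choose smooth real functions $\chi_k$ supported in $U_k$ with $\chi_k(x_k)=1$. Let $g$ lie in a small neighbourhood $\mathcal N$ of $f$ in $\mathcal E$, which may depend on the $\chi_k$. Put $\psi_j=f_j^{-1}g$ and $t^j_k=\psi_j(x_k)-x_k$. Apply Lemma 5.1 with $\phi_2=\mathrm{id}$ and $\phi_1=\mathrm{id}+\sum t_k^j\chi_k$. By (10) and (11), uniformly for $g\in\mathcal N$,
$$\int_V|\psi_j^*\beta_j\pm\beta_j|^2\le o(1)+C|t^j|^2\,\sup_{D_1}|q_j^0|\,\sum_k\int|\nabla\chi_k|^2.\tag{12}$$
We show that this contradicts the connectedness of $\mathcal E$.

*Case 1: $Q\not\equiv0$.* Choose $R\in(1,3/2)$ so that $Q$ has no zero on $|z|=R$. Write $f^{-1}g=\mathrm{id}+u$ and $\|u\|=\sup_{D_R}|u|$. Let $j\to\infty$ in (12), keeping only the integral over $1<|z|<3/2$. The Dirichlet integrals of the $\chi_k$ can be made arbitrarily small. Hence (7), Cauchy–Schwarz and the maximum principle give
$$\sup_{D_R}\big|Q(z+u)(1+u')^2-Q(z)\big|=o(\|u\|)\qquad\text{as }g\to f.$$
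It follows that $|u'|=O(\|u\|)$ on $|z|=R$, and therefore on $D_R$.

The point $f$ is not isolated in $\mathcal E$. Along some sequence $g\to f$ with $g\ne f$, the functions $u/\|u\|$ thus converge uniformly on $\overline{D_R}$ to a holomorphic function $\xi\not\equiv0$, and $Q'\xi+2Q\xi'=0$. So $Q\xi^2$ is constant. It vanishes at $x_i$ but not identically, a contradiction.

*Case 2: $Q\equiv0$.* Fix the $\chi_k$. The right side of (12) tends to $0$ uniformly on $\mathcal N$. Regard $V$ as a subset of $X$, and compare (12) for $g$ with (12) for $f$. This gives
$$\sup_{g\in\mathcal N}\int_V|g^*\beta_j\pm f^*\beta_j|^2\longrightarrow0.\tag{13}$$
Write $f^*q_j=Q_j\,dz^2$ on $V$. Then $Q_j\to0$ locally uniformly on $1<|z|<2$. On the other hand, the integral of $|Q_j|$ over $1.5<|z|<2.1$ is at least $1/2$ for large $j$.

Fix $R\in(2.2,2.8)$. Let $z_j$ maximize $|Q_j(z)|(R-|z|)^3$ on $1.5\le|z|\le R$. Let $m_j$ be the maximum, and put $\rho_j=R-|z_j|$. The numbers $m_j$ are bounded below by a positive constant. By Vitali's theorem, $Q_j/m_j\to0$ locally uniformly on $1<|z|<R$, which forces $\rho_j\to0$. Along a subsequence, $z_j\to z_*$ with $|z_*|=R$, and the functions
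$$T_j(w)=Q_j(z_j+\rho_jw)/|Q_j(z_j)|$$
converge on a half-plane $H\ni0$ to a holomorphic function $T$ with
$$|T(0)|=1,\qquad|T(w)|\le\operatorname{dist}(w,\partial H)^{-3}.\tag{14}$$

Since $\mathcal E$ is a non-degenerate continuum, $\mathcal N$ contains a non-degenerate continuum $\mathcal C\ni f$, which we choose independently of $R$. We claim that $g(z_*)=f(z_*)$ for all $g\in\mathcal C$.

Suppose not. The continuous function
$$g\longmapsto\rho_j^{-1}\,|f^{-1}g(z_j)-z_j|+|(f^{-1}g)'(z_j)-1|$$
on $\mathcal C$ vanishes at $f$, and its maximum tends to infinity with $j$. For each small $\varepsilon>0$ and large $j$, it therefore takes the value $\varepsilon$ at some $g_j$. In the coordinate $w$, a subsequence of the maps $f^{-1}g_j$ converges to an affine map $w\mapsto aw+b$ with $|a-1|+|b|=\varepsilon$.

In the same coordinate, $f^*q_j=(m_j/\rho_j)\,T_j\,dw^2$, and $m_j/\rho_j\to\infty$. So (13) shows that the affine map preserves $T\,dw^2$ near $0$. Letting $\varepsilon\to0$, we obtain a non-zero affine function $\xi$ with $T'\xi+2T\xi'=0$. Hence $T$ is a non-zero constant multiple of $\xi^{-2}$. This contradicts the cubic decay in (14) and proves the claim.

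Thus every $g\in\mathcal C$ agrees with $f$ somewhere on each circle $|z|=R$, for $2.2<R<2.8$. By the identity theorem $\mathcal C=\{f\}$, a contradiction. ∎

### 5.4. Near convexity

**Lemma 5.3.** *In the setting of §5.2, suppose that $r$ is small, $n$ is large and $\Lambda(q)\le|\nu|$. Then*
$$-2\pi\operatorname{Re}\sum_i\nu_it_i\le\Lambda(q)+4\pi\theta\sum_i|\nu_i||t_i|+C|\nu||t|^2.\tag{15}$$

*Proof.* We first find points $p_i$ with $|p_i-x_i|\le2|t_i|$, and diffeomorphisms $\phi_1,\phi_2$ supported in $U$ and within $C|t|$ of the identity in $C^1$, such that
$$\phi_2(x_i)=p_i,\qquad\phi_1(x_i)=\psi(p_i),\qquad E(-q^0,\phi_1)+E(q^0,\phi_2)\le C|\nu||t|^2.$$

If $\int_{D_2}|q^0|\le C|\nu|$, take $p_i=x_i$, $\phi_2=\mathrm{id}$ and $\phi_1=\mathrm{id}+\sum t_i\chi_i$ with fixed cutoffs, and use (10).

Otherwise Lemma 5.2 gives $0<\int_{D_2}|q^0|\le C|q^0(x_i)|$ for every $i$. Then
$$w_i(z)=|q^0(x_i)|^{-1/2}\int_{x_i}^z\sqrt{q^0}$$
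is a coordinate on a disc of uniform radius about $x_i$, with $|w_i'(x_i)|=1$ and uniformly bounded second derivative. By (9), the image under $\psi$ of the horizontal leaf $\{\operatorname{Im}w_i=0\}$ is nearly horizontal near $x_i$, and it passes through $x_i+t_i$. For small $r$, it therefore meets the vertical leaf $\{\operatorname{Re}w_i=0\}$ at a point $\psi(p_i)$ with $|p_i-x_i|\le2|t_i|$.

Using a fixed real cutoff $\chi$ with $\chi(0)=1$, define in the coordinate $w_i$
$$\phi_2(w)=w+\chi(w)\,w_i(p_i),\qquad\phi_1(w)=w+\chi(w)\,w_i(\psi(p_i)).$$
Then $\phi_2$ preserves $\operatorname{Im}w_i$ and $\phi_1$ preserves $\operatorname{Re}w_i$. Hence $E(q^0,\phi_2)=E(-q^0,\phi_1)=0$.

In both cases, Lemma 5.1 and (11) give
$$0\le\Lambda(q)+2\pi\operatorname{Re}\sum_i\nu_i\big(\psi(p_i)-p_i\big)+C|\nu||t|^2.$$
By (9), $|\psi(p_i)-p_i-t_i|\le\theta|p_i-x_i|\le2\theta|t_i|$. This proves (15). ∎

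Now pass from $z$ to the coordinate $\zeta=\tilde f(z)$ of the universal cover, and put $k_i=\tilde f'(x_i)$. The residue $\nu_i$ becomes $\nu_i/k_i$, and the displacement $t_i$ becomes $k_it_i+O(|t_i|^2)$. The numbers $|k_i|^{\pm1}$ and the implied constant are uniformly bounded for large $n$, by Lemma 4.1. So (15) holds in the same form in the flat coordinates of $M$. We use these coordinates from now on.

**Lemma 5.4.** *For small $r$, every $p\in M$ with $0<d(p,B)<r$ has a nearest point $b\in B$ such that*
$$\langle p-b,\,b'-b\rangle\le3\theta\,|p-b|\,|b'-b|\qquad\text{for all }b'\in B\text{ with }d(b,b')<r.$$

*Proof.* The image of $\mathcal F_n$ in $M$ is compact and contains $B$. By (Lim) it converges to $B$. Let $b_n=[f]$, with $f\in\mathcal F_n$, be a point of this image nearest to $p$. Along a subsequence, $b_n$ tends to a nearest point $b\in B$.

Fix a large $n$. Define $\nu\ne0$ by
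$$-2\pi\operatorname{Re}\sum\nu_iv_i=\langle p-b_n,v\rangle\qquad(v\in\mathbb C^N).$$
Put $y_i=\tilde f(\tilde x_i)$, and let $q_*\in\mathcal Q(Y\setminus f(P))$ be the Poincaré series of $\sum_i\nu_i(\zeta-y_i)^{-1}d\zeta^2$. Its residues are the $\nu_i$. We claim that
$$\inf\{\Lambda(q):\ q\in q_*+\mathcal Q(Y)\}=0.\tag{16}$$

Suppose the infimum is $\varepsilon>0$. The functional on $\mathbb Rq_*+\mathcal Q(Y)$ that vanishes on $\mathcal Q(Y)$ and equals $\varepsilon$ at $q_*$ is dominated by $\Lambda$. Lemma 2.2 gives $\lambda_1\in\mathcal Q(Y)^\perp$ with
$$I+2[\lambda_1]\le f_*A_n,\qquad\operatorname{Re}\int\lambda_1q_*>0.$$
Lemma 3.1, applied to $f$ and the identity, gives $\lambda_0\in\mathcal Q(Y)^\perp$ with $I+2[\lambda_0]\le f_*I$. Both $\lambda_0$ and $\lambda_1$ vanish on $f(X_n)$, where the right sides equal $I$.

Take $\lambda=(1-\delta)\lambda_1+\delta\lambda_0$, with $\delta>0$ so small that $\operatorname{Re}\int\lambda q_*>0$. Let $w_s$ be given by Lemma 2.1 with $Z=f(X_n)$. Then $w_s\circ f$ is conformal on $X_n$, and off $X_n$ we have
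$$G_{w_s\circ f}\le\big(K_n-s\delta(K_n-1)+o(s)\big)I.$$
So $w_s\circ f\in\mathcal F_n$ for small $s>0$.

The lift $\tilde w_s$, extended by the identity outside $\mathbb D$, is the principal solution of its Beltrami equation. Therefore $\tilde w_s(y_i)=y_i+sv_i+o(s)$, where
$$v_i=-\frac1\pi\int_{\mathbb D}\frac{\tilde\lambda(\zeta)}{\zeta-y_i}\,dA(\zeta).$$
Hence $\langle p-b_n,v\rangle=2\operatorname{Re}\int_Y\lambda q_*>0$. Thus $[w_s\circ f]$ is closer to $p$ than $b_n$ is. This contradiction proves (16).

Apply (15) to differentials from (16) with $\Lambda(q)\to0$, and to any $g$ with $[g]=b'$. Since $2\pi|\nu|=|p-b_n|$, we get
$$\langle p-b_n,b'-b_n\rangle\le\big(2\theta+C|b'-b_n|\big)\,|p-b_n|\,|b'-b_n|.$$
Take $r<\theta/C$ and let $n\to\infty$. ∎

**Proposition 5.5.** *For all large $N$, the set $B_N$ is a neighbourhood retract of $M_N$. Hence it is an absolute neighbourhood retract (ANR).*

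*Proof.* We use Michael's iteration [Mi]. Put $\delta(p)=d(p,B)$. On $\{0<\delta<r/10\}$ choose a locally finite partition of unity $(a_k)$ and points $b_k\in B$, such that $d(b_k,p)<2\delta(p)$ whenever $a_k(p)\ne0$. Set
$$F(p)=\sum_ka_k(p)\,b_k,$$
computed in the flat chart about $p$, and let $F$ be the identity on $B$. Then $|F(p)-p|\le2\delta(p)$, so $F$ is continuous.

Suppose $p'=F(p)\notin B$, and let $b$ be the nearest point to $p'$ given by Lemma 5.4. When $a_k(p)\neq0$ we have $|b_k-p'|\le4\delta(p)$, and hence $|b_k-b|\le8\delta(p)$. Therefore
$$|p'-b|^2=\sum_ka_k(p)\langle p'-b,b_k-b\rangle\le24\,\theta\,|p'-b|\,\delta(p).$$
So $\delta(F(p))\le\delta(p)/4$. The iterates of $F$ converge uniformly to a retraction of $\{\delta<r/10\}$ onto $B$. ∎

## 6. Proof of Theorem D

Let $\mathbb I^\infty$ be the Hilbert cube. We use three theorems from topology.

- The product of a compact metric ANR with $\mathbb I^\infty$ is a Hilbert cube manifold (Edwards; see [Ch]).
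- A map with cell-like fibres between compact Hilbert cube manifolds is a uniform limit of homeomorphisms (Chapman [Ch]).
- If each bonding map in an inverse sequence of compact metric spaces is a uniform limit of homeomorphisms, then the inverse limit is homeomorphic to each term (Brown [Br]).

Together they give the following.

**(Top)** *The limit of an inverse sequence of compact metric ANRs, whose bonding maps have cell-like fibres, is an ANR homotopy equivalent to each term.*

### The non-abelian case

If $\mathcal E$ is a point there is nothing to prove. Otherwise, for large $N$, the space $B_N$ is a cell-like ANR by Propositions 4.4 and 5.5, so it is contractible. By (6), Proposition 4.4 and (Top), the space $\mathcal E$ is a compact contractible ANR, that is, a compact absolute retract. This proves Theorem D(1).

The statement about domains in the sphere follows by deleting the three fixed points. On each compact subsurface containing them, a normalized univalent function extends to a homeomorphism of the sphere, and this homeomorphism is isotopic to the identity relative to the three points.

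It remains to prove path-connectedness when $h_*\pi_1(X)$ is abelian and non-trivial. There are three cases.

### The image is generated by a hyperbolic element

Let $Y=\mathbb D/\Gamma$, let $\gamma$ be the generator, and choose $X_1$ to carry $\gamma$. The incompressible subsurfaces in Lemma 4.2 are now annuli, and lifts commuting with $\Gamma$ are no longer unique. Let $\hat{\mathcal E}$ be the space of embeddings together with such a lift. Then $\mathcal E=\hat{\mathcal E}/\mathbb Z$, where $\mathbb Z$ acts by composing with powers of $\gamma$ on the component containing the $\tilde x_i$. We run Sections 4 and 5 for $\hat{\mathcal E}$, with the following changes.

*Compactness.* After applying elements of $\mathbb Z$, the points $\tilde f_j(\tilde x_1)$ stay away from the two fixed points of $\gamma$. The proof of Lemma 4.1 then applies. So $\mathcal E$ is compact.

*Extension.* Changing the lift corresponds to precomposing with a full turn of an annulus containing $X_n$. Such a turn is a trivial map equal to the identity on $X_n$. Thus every element of $\hat{\mathcal E}$ has trivial extensions inducing its lift. Choose $K_n$ to work for the $n$-th set of a compact exhaustion of $\hat{\mathcal E}$.

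*The sets $B_N$.* Lemma 4.3 is unchanged. For $N\ge1$, full turns define a free and proper action of $\mathbb Z$ on $M_N$, given by $\gamma$ in each coordinate. The map $\hat{\mathcal E}\to M_N$ is equivariant and proper, and $\mathcal E=\varprojlim B_N/\mathbb Z$. Statement (Lim) holds modulo $\mathbb Z$. It holds as written whenever $[f_j]_N$ stays in a compact set.

*Fibres.* Proposition 4.4 is unchanged for $N\ge1$. For $N=0$, its proof shows that each compact subset of $B_{N'}$ is null-homotopic in every $\mathbb Z$-invariant neighbourhood of $B_{N'}$. Hence the spaces $B_{N'}/\mathbb Z$ are connected, and so is $\mathcal E$.

*Local retractions.* Unless $\mathcal E$ is a point, every point of $\hat{\mathcal E}$ therefore lies in arbitrarily small non-degenerate continua. Section 5 then applies over each compact subset of $M_N$. It shows that $B_N$ is locally a neighbourhood retract, and hence an ANR.

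The spaces $B_N/\mathbb Z$ are thus compact connected ANRs, and the bonding maps have cell-like fibres. By (Top), $\mathcal E$ is path-connected.

### The target is a torus, $\mathbb C\setminus\{0\}$ or $\mathbb D\setminus\{0\}$

Let $f,g\in\mathcal E$ and $x\in X$. Postcompose with paths of translations, or of maps $z\mapsto az$ with $0<|a|\le1$, to arrange $f(x)=g(x)=y$. As in Lemma 4.2, the restrictions of $f$ and $g$ to each large compact subsurface differ by an ambient isotopy. Since $Y$ is homeomorphic to a topological group, the isotopy can be translated so that it fixes $y$.

Hence $f,g:X\setminus\{x\}\to Y\setminus\{y\}$ are homotopic on each compact subsurface. Their images on $\pi_1$ are non-abelian, since they contain a loop around $y$ and a loop essential in $Y$. By uniqueness of commuting lifts, they are homotopic on all of $X\setminus\{x\}$. Theorem D(1) joins them by a path of conformal embeddings. This path extends over $x$ by removal of singularities.

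### The image is generated by a parabolic element

Let $y$ be the corresponding puncture of $Y$, and let $f\in\mathcal E$. For large $n$, a boundary curve of $f(X_n)$ bounds a disc in $Y\cup\{y\}$ containing $f(X_n)$ and $y$. The increasing union of these discs is simply connected. It is conformally a disc, since $Y$ is hyperbolic.

Let $F$ be its Riemann map with $F(0)=y$. As $s$ decreases from $1$, the embeddings $F(s\,F^{-1}\circ f)$ move $f$ into any prescribed punctured disc about $y$. Any two elements of $\mathcal E$ can be moved into the same punctured disc, and they are homotopic there. The preceding case applies. This completes the proof of Theorem D. ∎

## References

[AIM] K. Astala, T. Iwaniec and G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[Be1] L. Bers, Fiber spaces over Teichmüller spaces, *Acta Math.* 130 (1973).

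[Be2] L. Bers, A new proof of a fundamental inequality for quasiconformal mappings, *J. Analyse Math.* 36 (1979).

[BLMM] V. Božin, N. Lakic, V. Marković and M. Mateljević, Unique extremality, *J. Analyse Math.* 75 (1998).

[Br] M. Brown, Some applications of an approximation theorem for inverse limits, *Proc. Amer. Math. Soc.* 11 (1960).

[Ch] T. A. Chapman, *Lectures on Hilbert Cube Manifolds*, CBMS Regional Conference Series 28, Amer. Math. Soc., 1976.

[DE] A. Douady and C. J. Earle, Conformally natural extension of homeomorphisms of the circle, *Acta Math.* 157 (1986).

[EE] C. J. Earle and J. Eells, A fibre bundle description of Teichmüller theory, *J. Differential Geom.* 3 (1969).

[EL] C. J. Earle and N. Lakic, Variability sets on Riemann surfaces and forgetful maps between Teichmüller spaces, *Ann. Acad. Sci. Fenn. Math.* 27 (2002).

[EM] C. J. Earle and C. McMullen, Quasiconformal isotopies, in *Holomorphic Functions and Moduli I*, MSRI Publ. 10, Springer, 1988, 143–154.

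[Ep] D. B. A. Epstein, Curves on 2-manifolds and isotopies, *Acta Math.* 115 (1966).

[FB] M. Fortier Bourque, The holomorphic couch theorem, *Invent. Math.* 212 (2018); arXiv:1503.05473.

[GL] F. P. Gardiner and N. Lakic, *Quasiconformal Teichmüller Theory*, Amer. Math. Soc., 2000.

[KPT] J. Kahn, K. M. Pilgrim and D. P. Thurston, Conformal surface embeddings and extremal length, *Groups Geom. Dyn.* 16 (2022); arXiv:1507.05294.

[Ma] V. Marković, Uniqueness of minimal diffeomorphisms between surfaces, *Bull. London Math. Soc.* 53 (2021).

[Mi] E. Michael, Paraconvex sets, *Math. Scand.* 7 (1959).

[Re] E. Reich, On the decomposition of a class of plane quasiconformal mappings, *Comment. Math. Helv.* 53 (1978).

[RS] E. Reich and K. Strebel, Extremal quasiconformal mappings with given boundary values, in *Contributions to Analysis*, Academic Press, 1974.

[SS] N. Sagman and D. Šarić, Holomorphic realizations of pairs of foliations on Riemann surfaces, arXiv:2609.12217 (2026).

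[St1] K. Strebel, On quasiconformal mappings of open Riemann surfaces, *Comment. Math. Helv.* 53 (1978).

[St2] K. Strebel, Point shift differentials and extremal quasiconformal mappings, *Ann. Acad. Sci. Fenn. Math.* 23 (1998).
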